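\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\ip}[1]{\langle#1\rangle}
\def\bR{\mathbb{R}}
\def\bn{\mathbf{n}}
\def\cD{\mathcal{D}}
\def\cJ{\mathcal{J}}
\def\cK{\mathcal{K}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\cV{\mathcal{V}}
\def\cX{\mathcal{X}}

\begin{document}
\title[Flat fronts with rough nonlinearities]{Smoothness of flat fronts for
filtration and Stefan type equations with rough nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R35, 35K65, 35B65, 80A22}
\keywords{Filtration equation, Stefan problem, free boundary, flatness}

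\begin{abstract}
We prove that flat free boundaries are smooth for the filtration equation
$\rho_t=\Delta\Phi(\rho)$ in every dimension. The function $\Phi$ is only
assumed to be Lipschitz, nondecreasing, and bounded by a superlinear power at
the origin. All nearby level sets are smooth in space and time, with uniform
estimates. The same is true for Stefan problems with any number of phases and
with anisotropic conductivities which are measurable in the temperature. The
proof combines a relative energy inequality for level sets with a Nash--Moser
iteration. An application to the eventual regularity of compactly supported
solutions is also given.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study degenerate parabolic equations whose nonlinearity is monotone but not
smooth. One model is the filtration equation
\begin{equation}\label{filt}
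\rho_t=\Delta\Phi(\rho),\qquad \rho\ge0,
\end{equation}
which describes a gas with a general equation of state in a porous medium.
Another is the enthalpy form of the Stefan problem with any number of phases.
Our question is whether a front which is close to a plane has to be smooth.

For the classical nonlinearities the answer is known. In the case
$\Phi(r)=r^m$, $m>1$, Caffarelli, V\'azquez, and Wolanski \cite{CVW,CW}
obtained Lipschitz and $C^{1,\alpha}$ free boundaries for large times under a
nondegeneracy condition on the data. Daskalopoulos and Hamilton \cite{DH} and
Koch \cite{Ko99} proved the smoothness of nondegenerate fronts. In \cite{KKV},
Kienzler, Koch, and V\'azquez showed that every solution trapped between two
nearby traveling waves has a smooth free boundary. They deduced that
compactly supported solutions have smooth free boundaries after a finite time.
A further local criterion was recently found by Liu, Wang, and Zhou \cite{LWZ}.
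For the Stefan problem, the regularity of flat fronts is due to Athanasopoulos,
Caffarelli, and Salsa \cite{ACS}, and higher regularity to Koch \cite{Ko98}.
De Silva, Forcillo, and Savin \cite{DFS} developed a perturbative approach in
the one-phase case; see also \cite{FGJ} for two phases. Kriventsov and
Soria-Carro \cite{KS} treated two phases without latent heat.

In these works the nonlinearity is smooth except at one value, where it has a
scale invariant model. Daskalopoulos and Rhee \cite{DR} obtained short time
smoothness for some special functions $\Phi$ other than powers, starting from
regular data. To our knowledge, no flatness theorem was known for a general
$\Phi$. The usual proofs do not apply to it. The rescalings of $\Phi$ need not
converge, the solution need not be smooth away from the front, and infinitely
many phase boundaries may accumulate there. For semilinear elliptic equations,
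Nadirashvili \cite{Na} and Koch and Nadirashvili \cite{KN} observed that
noncritical level sets can be much smoother than the solution. In that setting
the solution is known in advance to be $C^1$.

We answer the question affirmatively for the equation
\begin{equation}\label{main}
\rho_t=\Div\big(\sigma(\rho)A(u)\nabla u\big),\qquad u=\gamma(\rho),
\end{equation}
where $\gamma$ is nondecreasing and $A$ is a measurable, uniformly elliptic
matrix. Here $\sigma(\rho)=\rho$ in the one-phase case and $\sigma=1$ in the
multiphase case. We show that if $u$ is close to a planar traveling wave, then
the free boundary and all nearby level sets of $u$ are $C^\infty$ graphs in
space and time; see Theorems \ref{thm1} and \ref{thm2}. The estimates do not
depend on any modulus of continuity of $\gamma'$ or $A$.

In particular, Theorem \ref{thm1} applies to \eqref{filt} for every
nondecreasing Lipschitz function with $0\le\Phi(r)\le Cr^m$ for some $m>1$. No
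convexity, strict monotonicity, or doubling condition is needed. The porous
medium equation and the one-phase Stefan problem are two special cases. Theorem
\ref{thm2} allows unrelated conductivity matrices in the different phases, and
it is uniform under regularization of the enthalpy. In Theorem \ref{thm3} we
extend the eventual smoothness of the free boundary in \cite{KKV} to functions
$\Phi$ which need not be $C^1$ on any interval.

The proof of the flatness theorems uses neither blow-ups nor the comparison
principle. If the level sets were known to be graphs $x_n=h(t,x',s)$, then $h$
would solve an equation which is irregular only in the level $s$. Such
equations arise for laminates \cite{CKV,Do}. We use two techniques from
\cite{Do}: the normal derivative is recovered from the flux, and only the
regular variables are mollified. Since the level sets are not known to be
graphs, we define $h$ by rearranging them on vertical lines. The difference
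between $h$ and an approximate solution then satisfies a linear equation whose
error is the dissipation of a relative energy. This gives a superlinear
improvement of the approximation, which we iterate at a fixed scale in the
manner of Nash and Moser \cite{Mo}. Relative energies go back to Dafermos
\cite{Da}. Related descriptions of weak solutions by their level sets appear in
\cite{CP,Br}.

Section \ref{sec2} contains the notation and the main theorems, and Section
\ref{sec3} contains some local estimates for weak solutions. In Section
\ref{sec4} we compare a weak solution with a smooth family of graphs. The
flatness theorems are proved in Section \ref{sec5}, and the eventual regularity
in Section \ref{sec6}.

\section{Notation and main results}\label{sec2}

\subsection{Notation}
Let $n\ge1$. We write $z=(t,x)$, $x=(x',x_n)\in\bR^n$, and $z'=(t,x')\in\bR^n$.
Set $u_n=\partial u/\partial x_n$,
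$$
\nabla'f=(\partial_1f,\dots,\partial_{n-1}f,0),\qquad
\Div'G=\sum_{i<n}\partial_iG_i,
$$
$$
Q'_\tau=(-\tau,\tau)^n,\qquad Q=Q'_1\times(-3,3).
$$
The symbol $\partial^\alpha$ always denotes a derivative in $z'$. Constants $C$
depend only on $n$ and on the numbers $K,M\ge1$ below. Further dependence is
shown by a subscript.

\subsection{Assumptions}
The matrix $A=A(s)$ is Borel measurable and not necessarily symmetric, with
$|A|\le K$ and $A\xi\cdot\xi\ge|\xi|^2/K$. The function $\gamma$ is continuous
and nondecreasing on a closed interval $\cJ\subset[-K,K]$ containing $0$. It is
locally Lipschitz away from $0$, and $\gamma(0)=0$. We consider two cases:
\begin{itemize}
\item[(I)] $\cJ\subset[0,K]$, \ $\sigma(r)=r$, \ $r\gamma'(r)\le K$, \
$\gamma(r)\le Kr^{1/M}$;
\item[(II)] $\sigma(r)=1$, \ $\gamma'(r)\le K$.
\end{itemize}
The letter $r$ is a level of $\rho$ and $s=\gamma(r)$ is the corresponding
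level of $u$, so that $ds=\gamma'(r)\,dr$. A function of $r$ is also a function
of $s$, except at countably many values. In both cases
\begin{equation}\label{struct}
\sigma\,ds\le K\,dr,\qquad |\{r'\in\cJ:r'<r\}|\le2K\sigma(r).
\end{equation}
Moreover, for $\lambda\in(0,1]$,
\begin{equation}\label{lower}
\sigma\ge\lambda^M/C\quad\text{if $s\ge\lambda$ in case (I), and at all levels
in case (II).}
\end{equation}

\subsection{Weak solutions}
Let $\Phi(r)=\int_0^r\sigma\gamma'$. A weak solution of \eqref{main} is a
measurable function $\rho$ with values in $\cJ$ such that
$\nabla\Phi(\rho)\in L_{2,\mathrm{loc}}$ and
$\rho_t=\Div(A(u)\nabla\Phi(\rho))$ in distributions. By \eqref{lower}, the
function $u$ in case (II), and $\max(u,\kappa)$ for $\kappa>0$ in case (I), is
a Lipschitz function of $\Phi(\rho)$. This defines $\nabla u$, if we put
$\nabla u=0$ on $\{u=0\}$. Recall that $\nabla u=0$ a.e.\ on $u^{-1}(\cN)$ for
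every null set $\cN\subset\bR$.

For $A=I$, case (I) is \eqref{filt} with the pressure
$\gamma(r)=\int_0^r\Phi'(y)y^{-1}dy$. It holds on bounded intervals whenever
$\Phi$ is nondecreasing and Lipschitz and $0\le\Phi(r)\le Cr^m$ with $m>1$. In
case (II), $\rho$ is the enthalpy and $u$ is the temperature. Each interval on
which $\gamma$ is constant is a phase transition.

\subsection{Main results}
The first theorem concerns a front which advances into the vacuum.

\begin{theorem}\label{thm1}
Assume {\rm(I)} and $A_{nn}=1$. There is $\eta=\eta(n,K,M)>0$ with the
following property. Let $\rho$ be a weak solution of \eqref{main} in $Q$ such
that
$$
(x_n+t-\eta)_+\le u\le(x_n+t+\eta)_+,\qquad
\rho=0\ \text{ where }x_n+t<-\eta .
$$
Then there is a function $h(z',s)$ on $Q'_{1/2}\times[0,1/2)$, Lipschitz in
$s$, such that
\begin{equation}\label{est}
\tfrac12\le h_s\le2,\qquad |\partial^\alpha h|+|\partial^\alpha h_s|\le
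C_\alpha\quad\text{for all }\alpha,
\end{equation}
and, up to null sets in $Q'_{1/2}\times(-3,3)$,
$$
\{u>s\}=\{x_n>h(z',s)\},\qquad \{\rho>0\}=\{x_n>h(z',0)\}.
$$
\end{theorem}

The second theorem is the multiphase counterpart. Its condition on $A_{nn}$
says that $u=x_n+at$ is a solution. For $A=I$ the condition holds with $a=0$,
whatever $\gamma$ is.

\begin{theorem}\label{thm2}
Assume {\rm(II)}. Suppose that, for some constants $a_0$ and $a\in[-1,1]$, we
have $A_{nn}(\gamma(r))=a_0+ar$ for a.e.\ $r$ with $\gamma'(r)>0$. There is
$\eta=\eta(n,K)>0$ with the following property. If $\rho$ is a weak solution of
\eqref{main} in $Q$ and $|u-x_n-at|\le\eta$, then there is a function $h$ on
$Q'_{1/2}\times(-1/2,1/2)$, Lipschitz in $s$, which satisfies \eqref{est} and
$$
\{u>s\}=\{x_n>h(z',s)\}
$$
up to null sets in $Q'_{1/2}\times(-3,3)$.
\end{theorem}

\begin{remark}
The conditions on $A_{nn}$ are normalizations. In case (I) one replaces $u$ by
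$\int_0^uA_{nn}\,ds$. In case (II), suppose that $U(x_n+at)$ is a traveling
wave with $U(0)=0$ and with $U'$ between two positive constants. Then one
replaces $u$ by $U^{-1}(u)$.
\end{remark}

\begin{remark}\label{darcy}
The free boundary conditions hold classically; see \eqref{limit}. In case (I)
with $A=I$, the front moves with normal velocity equal to the limit of
$|\nabla u|$. No smoothness across the level sets can be expected, since the
density of the traveling wave is as rough as $\gamma^{-1}$.
\end{remark}

\begin{remark}
Suppose that solutions $u_i$, with possibly different $\gamma_i$ and $A_i$,
satisfy the hypotheses of Theorem \ref{thm2} with the same $K$ and converge
uniformly. By \eqref{est} and interpolation, their level sets converge in
$C^\infty$, uniformly for $|s|\le1/4$. This applies to regularizations of the
Stefan problem. On the other hand, the Hele-Shaw and Richards equations are not
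covered, because they violate the bound $\sigma\gamma'\le K$.
\end{remark}

Our last result has no flatness assumption.

\begin{theorem}\label{thm3}
Let $m>1$, and let $\Phi$ be locally Lipschitz on $[0,\infty)$ with
$$
r^{m-1}/K\le\Phi'(r)\le Kr^{m-1}\ \text{ a.e.},\qquad
\lim_{r\to0}\Phi(r)/r^m=1 .
$$
Let $\rho$ solve \eqref{filt} in $(0,\infty)\times\bR^n$ with nonnegative,
nonzero, bounded, and compactly supported initial data. Then there is
$T<\infty$ such that $\partial\{\rho>0\}$ is a $C^\infty$ hypersurface in
$\{t>T\}$. It moves with normal velocity $|\nabla u|$.
\end{theorem}

\section{Some auxiliary estimates}\label{sec3}

In this section $\rho$ is a weak solution in an open set, in either case. We
begin with a form of the chain rule of Alt and Luckhaus \cite{AL} and Carrillo
\cite{Ca}. Its proof is recalled in the Appendix.

\begin{lemma}\label{chain}
We have $\sigma|\nabla u|^2\in L_{1,\mathrm{loc}}$, with local bounds depending
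only on $n$, $K$, and the distance to the boundary. Suppose that $\psi(z,s)$
has compact support in $z$, and that $\psi$ and all its $z$-derivatives are
Lipschitz in $s$. Then
$$
\int\!\int_0^{\rho(z)}\psi_t(z,\gamma(r))\,dr\,dz
=\int\sigma A\nabla u\cdot(\nabla_x\psi+\psi_s\nabla u)\,dz,
$$
where the right-hand side is evaluated at $s=u(z)$.
\end{lemma}

The next lemma is of De Giorgi type. Let
$P_\lambda=z_0+(-\lambda,\lambda)^{n+1}$, and let $B_\lambda\subset\bR^n$ be a
ball of radius $\lambda$ with a fixed center. The sets below are assumed to lie
in the domain of $\rho$.

\begin{lemma}\label{DG}
There is $C_1=C_1(n,K,M)$ such that the following holds for
$\lambda\in(0,1/2)$.

{\rm i)} Let $[k-\lambda,k+\lambda]\subset\gamma(\cJ)$, with $k\ge2\lambda$ in
case {\rm(I)}. If $|\{\pm(u-k)>0\}\cap P_\lambda|\le\lambda^{C_1}$, then
$\pm(u-k)\le\lambda$ in $P_{\lambda/2}$.

{\rm ii)} In case {\rm(I)}, let $t_1-t_0\le3$ and suppose that $\rho=0$ in
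$B_\lambda$ for $t$ near $t_0$. If
$\int_{t_0}^{t_1}\!\int_{B_\lambda}\rho\le\lambda^{C_1}$, then $\rho=0$ in
$(t_0,t_1)\times B_{\lambda/2}$.
\end{lemma}

\begin{proof}
Let $f(s)=(s-k)_+$ or $-(k-s)_+$. Let $\beta\ge0$ be the primitive of
$f\circ\gamma$ which vanishes on $\gamma^{-1}(k)$. Lemma \ref{chain} with
$\psi=\zeta^2f$ gives
\begin{equation}\label{energy}
\sup_t\int\zeta^2\beta(\rho)+\iint\zeta^2\sigma|\nabla f(u)|^2
\le C\iint\big(|\zeta\zeta_t|\beta(\rho)+\sigma f(u)^2|\nabla\zeta|^2\big).
\end{equation}
For $g$ with compact support in $x$ we have the Sobolev inequality
$$
\iint|g|^{2+4/n}\le C[g]^{1+2/n},\qquad
[g]:=\sup_t\int g^2+\iint|\nabla g|^2 .
$$
In both parts we obtain a recursion
$y_{i+1}\le C^{i+1}\lambda^{-C}y_i^{1+\alpha}$ with $\alpha=\alpha(n,K,M)>0$. It
implies $y_i\to0$ if $y_0\le\lambda^{C_1}$ and $C_1$ is large. Put
$\lambda_i=(1+2^{-i})\lambda/2$.

i) We take the upper sign; the other case is the same. Let
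$k_i=k+(1-2^{-i})\lambda$ and $y_i=|\{u>k_i\}\cap P_{\lambda_i}|$. Let $\zeta$
be a cutoff between $P_{\lambda_{i+1}}$ and $P_{\lambda_i}$, and put
$g=\zeta\min\{(u-k_i)_+,2^{-i-1}\lambda\}$. We use \eqref{energy} at the level
$k_i$, and \eqref{struct} and \eqref{lower} between the levels $k_i$ and
$k_{i+1}$. This gives $[g]\le C4^i\lambda^{-M-2}y_i$. Since
$g=2^{-i-1}\lambda$ on the set measured by $y_{i+1}$, the recursion follows.

ii) Let $y_i=\int_{t_0}^{t_1}\!\int_{B_{\lambda_i}}\rho$. Let $\zeta(x)$ be a
cutoff in $B_{\lambda_i}$ which equals $1$ on the ball $B'$ of radius
$(\lambda_i+\lambda_{i+1})/2$. For $\kappa\in(0,1]$ and $g=\zeta(u-\kappa)_+$,
the inequality \eqref{energy} gives $[g]\le C4^i\lambda^{-2}\kappa^{-M}y_i$.
Hence
$$
|\{u>2\kappa\}\cap((t_0,t_1)\times B')|
\le C^{i+1}(\lambda\kappa)^{-C}y_i^{1+2/n}.
$$
The equation can be written as $\rho_t=\sum\partial_k\partial_lG_{kl}(u)$, where
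$G(u)=\int_0^u\sigma A\,ds$ and $|G(u)|\le Cu\rho$. Testing it with a cutoff
between $B_{\lambda_{i+1}}$ and $B'$, we get
$$
y_{i+1}\le C4^i\lambda^{-2}\int_{t_0}^{t_1}\!\!\int_{B'}u\rho
\le C^{i+1}\lambda^{-C}\big(\kappa y_i+\kappa^{-C}y_i^{1+2/n}\big).
$$
It remains to take $\kappa=y_i^\alpha$ with a small $\alpha>0$.
\end{proof}

\section{Comparison with smooth profiles}\label{sec4}

In this section and the next, $\rho$ is as in Theorem \ref{thm1} or Theorem
\ref{thm2}, with $\eta\le1/4$. We set $a=1$ in case (I) and $M=1$ in case (II).
For $\tau\le1$, let $I_\tau$ be the interior of $\{r:|\gamma(r)|<\tau\}$, and
$$
\Omega_\tau=Q'_\tau\times I_\tau,\qquad
E_\tau=\{z\in Q:(z',\rho(z))\in\Omega_\tau\},\qquad
\chi(z,r)=1_{\rho(z)>r}.
$$
When a function of $(z',r)$ is used on $E_\tau$, it is evaluated at
$r=\rho(z)$.

By flatness, for $r\in I_1$ we have $\chi=1$ if $x_n>5/2$ and $\chi=0$ if
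$x_n<-5/2$. Suppose that $\psi$ has compact support in $z'\in Q'_\tau$ and in
$|s|<\tau$. Then a cutoff in $x_n$ which equals $1$ on $[-5/2,5/2]$ changes
neither side of the identity in Lemma \ref{chain}. Thus
\begin{equation}\label{kin}
\int_Q\int_{I_\tau}\psi_t\,\chi\,dr\,dz
=\int_{E_\tau}\sigma A\nabla u\cdot(\nabla_x\psi+\psi_s\nabla u)\,dz .
\end{equation}

\subsection{Profiles}
If the level sets of a solution are graphs $x_n=H(z',s)$, then \eqref{main}
becomes
\begin{equation}\label{hodo}
F=A\bn\cdot\bn/H_s,\qquad
d(\sigma F)=-H_t\,dr-\sigma\Div'(A\bn)\,ds,
\end{equation}
where $\bn=e_n-\nabla'H$ and $F$ is the flux. We shall impose the second
equation exactly and the first one approximately. Define
$$
\cK f(z',r)=\frac1{\sigma(r)}\int_0^r\big(\sigma\Div'(A\nabla'f)\,ds-f_t\,dr\big).
$$
By \eqref{struct}, $\cK f$ is a sum of terms $\partial^\alpha\cK_\alpha f$ with
$|\alpha|\le2$. Each $\cK_\alpha$ acts in the level only, and it is bounded in
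$L_\infty$ and from $L_1(dr)$ to $L_1(\sigma\,ds)$.

The traveling wave corresponds to $H_0=s-at$, with $F_0=1$ in case (I) and
$F_0=a_0+ar$ in case (II). Note that $1/K\le F_0\le K$ on $I_1$. Let
$\tau\ge1/2$. A \emph{profile} on $\Omega_\tau$ is a pair $H(z',s)$, $F(z',r)$
with the following properties.
\begin{itemize}
\item All the derivatives $\partial^\alpha H$ are bounded and Lipschitz in $s$.
\item $F=F_*(z')+\cK H$, where $F_*$ is smooth with bounded derivatives, and
$F_*=0$ in case (I).
\item The pair is close to the traveling wave:
\end{itemize}
\begin{equation}\label{small}
\max_{|\alpha|\le3}\big\|\partial^\alpha(H-H_0,\,H_s-1,\,F-F_0)\big\|_\infty
\le\frac1{4K}.
\end{equation}
The \emph{residual} of the profile is $R=A\bn\cdot\bn/H_s-F$.

There is a Borel null set $\cN$ of values $s$ outside of which $H_s$ exists for
all $z'$, the bound \eqref{small} holds, and $\gamma^{-1}(s)$ is a point. At
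the levels $r$ with $\gamma(r)\in\cN$ we \emph{define} $H_s=A\bn\cdot\bn/F$, so
that $R=0$ there. This convention takes care of possible mushy regions. At
every level, $H_s$ and $F$ lie between $1/C$ and $C$.

Given a profile, let $\bar\chi=1_{x_n>H}$, and define on $\Omega_\tau$
$$
h=3-\int_{-3}^3\chi\,dx_n,\qquad w=h-H,\qquad
q=\int_{-3}^3(H-x_n)(\chi-\bar\chi)\,dx_n .
$$
The function $h$ is nondecreasing and right continuous in $r$, and
$w=\int(\bar\chi-\chi)\,dx_n$. The integrand of $q$ is nonnegative. Since
$\int(\chi-1_{x_n>h})\,dx_n=0$, we have
\begin{equation}\label{var}
q=\frac{w^2}2+q_0,\qquad q_0:=\int_{-3}^3|h-x_n|\,|\chi-1_{x_n>h}|\,dx_n,
\end{equation}
and $q_0$ does not depend on the profile. On $E_\tau$ we define
$$
v=x_n-H,\quad V=\bn-H_s\nabla u,\quad Y=u_n\bn-\nabla u,\quad
J=A\nabla u\cdot\nabla u-Fu_n .
$$
Formally $V=\nabla v$. Set
$$
g=A\bn\cdot\bn/H_s^2,\qquad b=(A+A^T)\bn/H_s .
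$$
The relations $H_s\nabla u=\bn-V$ and $V=H_sY+V_n\bn$ give $|Y|\le C|V|$ and
\begin{align}
A\nabla u\cdot V&=A\bn\cdot Y+(F+R)V_n-AV\cdot V/H_s,\label{alg1}\\
J&=Ru_n-gV_n-b\cdot Y+AV\cdot V/H_s^2.\label{alg2}
\end{align}

For fixed $z'$, denote by $\ip f$ the measure on $I_\tau$ which is the image of
$f\,dx_n$ under the map $x_n\mapsto\rho(z',x_n)$.

\begin{lemma}\label{lines}
For a.e.\ $z'$,
$$
\ip{u_n}=ds,\quad \ip{vu_n}=w\,ds,\quad \ip{V_n}=dw,\quad
\ip Y=\nabla'w\,ds,\quad \ip J=j\,ds,
$$
where $j$ is a function. Moreover, for a.e.\ $s$,
\begin{equation}\label{flux}
j=j_*(z')+\cK w
\end{equation}
in distributions in $z'$, with $j_*=0$ in case {\rm(I)}.
\end{lemma}

\begin{proof}
Let $f(s)$ be a bounded Borel function with compact support in $(-\tau,\tau)$,
and in $(0,\tau)$ in case (I). Let $\tilde f(s)=\int_{-1}^sf$. Then
$\tilde f(u)$ is a Sobolev function. It equals $0$ near $x_n=-3$ and $\int f$
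near $x_n=3$, and
$$
\int_{-3}^3\tilde f(u)\,dx_n=\int f\,(3-h)\,ds .
$$
Integrating $\partial_n\tilde f(u)$ against $1$ and $x_n$, we get
$\ip{u_n}=ds$ and $\ip{x_nu_n}=h\,ds$. Differentiating the last display in
$x'$, we get $\ip{\nabla'u}=-\nabla'h\,ds$. By definition $\ip1=dh$. These
facts give the first four identities. The measures $\ip{\nabla u}$ and $\ip J$
are absolutely continuous with respect to $ds$, because $\nabla u$ vanishes
a.e.\ on the preimages of null sets.

Next take $\psi=\psi(z',s)$ in \eqref{kin}. Since
$\ip{\nabla u}=(e_n-\nabla'h)\,ds$, we obtain
$$
\iint\sigma(j+F)\psi_s\,ds\,dz'
=-\iint h\,\big(\psi_t\,dr+\sigma\Div'(A\nabla'\psi)\,ds\big)\,dz'.
$$
Hence $\sigma(j+F-\cK h)$ does not depend on the level. In case (I) it is zero,
because $\psi$ need not vanish at $s=0$. Subtracting $F=F_*+\cK H$ gives
\eqref{flux}.
\end{proof}

Since $V_n=1-H_su_n$, we have $1\le2H_su_n+V_n^2$. Therefore
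\begin{equation}\label{one}
\ip1\le C\,ds+\ip{|V|^2}.
\end{equation}

\subsection{Energy and pointwise estimates}
We measure the error of a profile by
$$
\cX(\tau)=\int_{\Omega_\tau}q\,dr\,dz',\quad
\cV(\tau)=\int_{E_\tau}\sigma|V|^2\,dz,\quad
\cR(\tau)=\int_{\Omega_\tau}\sigma R^2\,ds\,dz'.
$$
We say that the profile is \emph{$\theta$-close} on $\Omega_\tau$ if
$\chi=\bar\chi$ a.e.\ on the set where $(z',r)\in\Omega_\tau$ and
$|x_n-H|>\theta$. In this case $|w|\le\theta$ on $\Omega_\tau$ and
$|v|\le\theta$ on $E_\tau$.

\begin{lemma}\label{cacc}
Let $8\theta\le\delta\le1/4$. If a profile is $\theta$-close on $\Omega_\tau$
and $|R|\le\theta$, then
$$
\cV(\tau-\delta)\le C\delta^{-2}\cX(\tau)+C\cR(\tau)
+C\theta\delta^{-1}\cV(\tau).
$$
\end{lemma}

\begin{proof}
Let $\xi(z',s)$ be a cutoff between $(-\tau+\delta,\tau-\delta)^{n+1}$ and
$(-\tau+\delta/2,\tau-\delta/2)^{n+1}$, and put $\zeta=\xi^2$. We take
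$\psi=\zeta(H-x_n)$ in \eqref{kin}. Since
$\psi_t\bar\chi=-\partial_t(\zeta(x_n-H)_+)$ has zero integral, the left-hand
side equals
$$
\iint\zeta_tq\,dr\,dz'-\iint\zeta wH_t\,dr\,dz'.
$$
We substitute for $H_t\,dr$ from the second equation in \eqref{hodo} and
integrate by parts. In case (I) there is no boundary term at $r=0$, since
$\sigma(0)=0$. By Lemma \ref{lines},
\begin{align*}
-\iint\zeta wH_t\,dr\,dz'
&=\iint\zeta w\,\big(d(\sigma F)+\sigma\Div'(A\bn)\,ds\big)\,dz'\\
&=-\int\sigma\zeta(FV_n+A\bn\cdot Y)\,dz
-\int\sigma vu_n(F\zeta_s+A\bn\cdot\nabla'\zeta)\,dz .
\end{align*}
The right-hand side of \eqref{kin} is
$$
-\int\sigma\zeta A\nabla u\cdot V\,dz
-\int\sigma v\,A\nabla u\cdot(\nabla'\zeta+\zeta_s\nabla u)\,dz .
$$
Using \eqref{alg1}, we arrive at the identity
\begin{equation}\label{rel}
\iint\zeta_tq\,dr\,dz'=\int\sigma\Big(\zeta\frac{AV\cdot V}{H_s}-\zeta RV_n
+v\,AY\cdot\nabla'\zeta-v\zeta_sJ\Big)dz .
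\end{equation}
By \eqref{alg2}, $|J|\le C(|R|+|V|+|V|^2)$. Cauchy's inequality and
$|v|\le\theta$ now give
$$
\int\sigma\xi^2|V|^2\le C\delta^{-1}\cX(\tau)+C\int_{E_\tau}\sigma R^2
+C\delta^{-2}\int_{E_{\tau-\delta/2}}\sigma v^2+C\theta\delta^{-1}\cV(\tau).
$$
By \eqref{one}, $\int_{E_\tau}\sigma R^2\le C\cR(\tau)+\theta^2\cV(\tau)$.

It remains to bound the integral of $\sigma v^2$. Fix
$z\in E_{\tau-\delta/2}$ and consider $f(r)=\sigma(r)(H-x_n)^2$. Since
$|v|\le\theta$, either $H=x_n$ at some level $\bar r\in I_\tau$, or we are in
case (I) and $x_n\le H(z',0)$. In the latter event let $\bar r=0$. Then
$f(\bar r)=0$, and \eqref{struct} gives
$$
|f'|\le C|H-x_n|=C(H-x_n)(\chi-\bar\chi)
$$
between $\bar r$ and $\rho(z)$. Thus
$\sigma v^2\le C\int_{I_\tau}(H-x_n)(\chi-\bar\chi)\,dr$. Integrating in $z$,
we obtain $\int_{E_{\tau-\delta/2}}\sigma v^2\le C\cX(\tau)$.
\end{proof}

\begin{lemma}\label{sup}
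There is $C_0=C_0(n,K,M)\ge M+1$ with the following property. Let
$8\lambda\le8\theta\le\delta\le1/4$. If a profile is $\theta$-close on
$\Omega_\tau$ and $\cX(\tau)\le\lambda^{2C_0}$, then it is $\lambda$-close on
$\Omega_{\tau-\delta}$.
\end{lemma}

\begin{proof}
Let $\mu=\lambda/C$, with $C$ large compared with the Lipschitz constant of
$H$. Fix $(z_0',r_0)\in\Omega_{\tau-\delta}$, and let $s_0=\gamma(r_0)$ and
$z_0=(z_0',y)$. Since $|H|\le9/4$, we only need to consider $|y|\le5/2$.

Suppose that $y>H(z_0',s_0)+\lambda$. Let $z\in P_\mu$ be a point with
$u(z)<s_0+2\mu$. For the levels with $s_0+2\mu\le s\le s_0+3\mu$ we have
$\chi=0$ and $x_n-H\ge\lambda/2$. By \eqref{struct} and \eqref{lower}, these
levels have $dr$-measure at least $\mu^{M+1}/C$. Hence
$$
|\{u<s_0+2\mu\}\cap P_\mu|\le C\lambda^{2C_0-M-2}\le\mu^{C_1}
$$
if $C_0$ is large. By Lemma \ref{DG} i), $u\ge s_0+\mu$ near $z_0$.

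Suppose that $y<H(z_0',s_0)-\lambda$. In case (II), and in case (I) when
$s_0\ge4\mu$, the same argument with $k=s_0-2\mu$ gives $u\le s_0-\mu$ near
$z_0$.

There remains case (I) with $s_0<4\mu$. Write $z_0=(t_0,x_0)$. Since
$H_t\le-1/2$, we have
$$
x_n<H(z',0)-\lambda/4\quad\text{in }D:=(t_0-6\theta,t_0+\mu)\times B_\mu(x_0).
$$
In the part of $D$ where $t<t_0-4\theta$ we even have $x_n<H(z',0)-\theta$, so
$\rho=0$ there by $\theta$-closeness. Also,
$\frac\lambda4\int_D\min(\rho,\sup I_\tau)\le\cX(\tau)$ and
$\sup I_\tau\ge1/C$. Hence $\int_D\rho\le\mu^{C_1}$, and Lemma \ref{DG} ii)
gives $\rho=0$ near $z_0$.

In each case $\chi=\bar\chi$ in a neighborhood of $(z_0,r_0)$.
\end{proof}

\section{Flat solutions}\label{sec5}

We now prove Theorems \ref{thm1} and \ref{thm2}. Given small numbers $\delta$
and $\epsilon$, set
$$
\kappa=\delta^4,\qquad\ell=\kappa^{2M+6},\qquad
\lambda=\epsilon^{1/C_0},\qquad\theta=\lambda^{1/3}.
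$$
Let $L_0=3C_0(n+6)(8M+24)$. We always assume $\epsilon\le\delta^{L_0}$, which
means that $\theta\le\ell^{n+6}$. A profile is called
\emph{$\epsilon$-accurate} on $\Omega_\tau$ if it is $\theta$-close and
$$
|R|\le\theta,\qquad\cX(\tau)+\cV(\tau)+\cR(\tau)\le\epsilon^2 .
$$
This property is preserved when $\epsilon$ is increased.

Fix a real Schwartz function $\mathsf k$ on $\bR^n$ with integral $1$ and with
all higher moments equal to zero. Fix $\xi\in C_0^\infty(Q'_1)$ with $\xi=1$ on
$Q'_{1/2}$. Let $S$ be the convolution in $z'$ with
$c\,\ell^{-n}\mathsf k(y/\ell)\xi(y/\delta)$, where $c$ makes the integral equal
to $1$. Since $\ell/\delta\le\delta$, the moment of order $\alpha\ne0$ of this
kernel is $O(\ell^{|\alpha|}\delta^N)$ for every $N$. By Taylor's formula,
\begin{equation}\label{taylor}
|f-Sf|\le C_N\ell^N\max_{|\alpha|=N}\|\partial^\alpha f\|_\infty
+C_N\delta^N\max_{|\alpha|<N}\ell^{|\alpha|}\|\partial^\alpha f\|_\infty .
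\end{equation}

\subsection{Improvement of a profile}

\begin{proposition}\label{step}
There is $\delta_*=\delta_*(n,K,M)>0$ with the following property. Let
$\delta\le\delta_*$, $\epsilon\le\delta^{L_0}$, and $\tau\ge5/8$. Suppose that
$(H,F)$ is $\epsilon$-accurate on $\Omega_\tau$, that it satisfies
\eqref{small} with the bound $1/(8K)$, and that
\begin{equation}\label{smoothR}
|(I-S)(R/g)|\le\epsilon^2\quad\text{a.e.\ in }\Omega_{\tau-\delta}
\text{ with respect to }ds\,dz' .
\end{equation}
Then there is a profile $(H^+,F^+)$ which is $\delta^{1/2}\epsilon$-accurate on
$\Omega_{\tau-4\delta}$. Moreover, with $\phi=H^+-H$,
\begin{equation}\label{incr}
|\partial^\alpha(\phi,\nabla'\phi,\phi_s,F^+-F)|\le C_\alpha\theta\ell^{-|\alpha|}
\quad\text{for all }\alpha .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{sup}, the profile is $\lambda$-close on $\Omega_{\tau-\delta}$.
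In particular $|w|\le\lambda$ there. For either of the measures
$\sigma\,ds\,dz'$ and $dr\,dz'$ we use the norm
$$
\|f\|_*=\inf\big\{\|f_1\|_{L_2}+\theta^{1/2}\epsilon^{-1}\|f_2\|_{L_1}:
f=f_1+f_2\big\}.
$$
It is monotone in $|f|$ and invariant under translations in $z'$. If
$|f|\le C\theta$, then $|f|\le|f_1|+\min(|f_2|,C\theta)$, and therefore
\begin{equation}\label{star}
\|f\|_{L_2}\le C\|f\|_*+C\theta^{1/2}\epsilon .
\end{equation}
In Steps 1--3 the measure is $\sigma\,ds\,dz'$, unless another one is
indicated.

{\em Step 1: The derivatives of $w$.}
Let $\nu=\ip{|V|^2}$, and let $\cD$ be the density of its absolutely continuous
part with respect to $ds$. Then
$\iint\sigma\cD\,ds\,dz'\le\iint\sigma\,d\nu\,dz'\le\epsilon^2$. Use
$|V|\le T+|V|^2/T$ and \eqref{one}, and optimize in $T\in(0,1]$. This shows
that the absolutely continuous part of $\ip{|V|}$ has density at most
$C(\sqrt\cD+\cD)$. Put
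$$
\omega=-(j+b\cdot\nabla'w)/g .
$$
By Lemma \ref{lines} and \eqref{alg2},
\begin{equation}\label{derw}
|\nabla'w|+|j|+|\omega|\le C(|R|+\sqrt\cD+\cD),\qquad
\|(\nabla'w,j,\omega)\|_*\le C\epsilon .
\end{equation}
Dividing \eqref{alg2} by $g$ and taking images, we get
\begin{equation}\label{dw}
dw=(R/g+\omega)\,ds+\nu',\qquad
\nu':=\Big\langle\frac{AV\cdot V}{A\bn\cdot\bn}\Big\rangle,\qquad
0\le\nu'\le C\nu .
\end{equation}

The flux $j$ also has a bound which is uniform in the level. In case (II) we
determine $j_*$ by averaging \eqref{flux} over $|s|<1/2$. In both cases we find
that, at each level in $I_{\tau-\delta}$,
$$
j=j^0+\sum_{|\alpha|\le2}\partial^\alpha j^1_\alpha,\qquad
\|j^0\|_{L_1(Q'_{\tau-\delta})}\le C\epsilon,\qquad|j^1_\alpha|\le C\lambda .
$$
The functions $g^{\pm1}$ and $b$ are bounded in $C^2_{z'}$ by \eqref{small}.
Moving the derivatives onto them and onto the kernel of $S$, we obtain in
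$\Omega_{\tau-2\delta}$
\begin{equation}\label{Sj}
\big|\partial^\alpha\big(Sj,\,S\omega,\,S\nabla'w,\,S(g\omega),\,
S(b\cdot\nabla'w)\big)\big|\le C_\alpha\lambda\ell^{-n-2-|\alpha|}.
\end{equation}

{\em Step 2: The new profile.}
Choose $r_*$ with $s_*:=\gamma(r_*)=\tau-2\delta$. On $\Omega_{\tau-2\delta}$
define
$$
\phi(z',s)=Sw(z',r_*)-\int_s^{s_*}S(R/g+\omega)\,ds,
$$
$$
H^+=H+\phi,\qquad F^+=F+Sj_*+\cK\phi .
$$
By \eqref{dw} and \eqref{flux},
$$
\Gamma:=\phi-Sw=S\big[\nu'((r,r_*])\big],\qquad F^+-F=Sj+\cK\Gamma .
$$
Fubini's theorem and \eqref{struct} give
\begin{equation}\label{GammaL1}
\|\partial^\alpha\Gamma\|_{L_1(dr\,dz')}\le C_\alpha\ell^{-|\alpha|}\epsilon^2 .
\end{equation}
We have $|\partial^\alpha S(R/g)|\le C_\alpha\theta\ell^{-|\alpha|}$. We use
this bound for $|s|<\lambda$. For the other levels we use \eqref{lower} and
$\iint\sigma|R|\le C\epsilon\le C\lambda^{M+1}$. The result is
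$$
\int|\partial^\alpha S(R/g)|\,ds\le C_\alpha\lambda\ell^{-n-|\alpha|}.
$$
Together with \eqref{Sj}, this yields
\begin{equation}\label{Gammasup}
|\partial^\alpha\phi|+|\partial^\alpha\Gamma|
\le C_\alpha\lambda\ell^{-n-2-|\alpha|},\qquad
|\partial^\alpha(F^+-F)|\le C_\alpha\lambda\ell^{-n-4-|\alpha|}.
\end{equation}
Since $\lambda\ell^{-n-4}\le\theta^2$, we have proved \eqref{incr}. Since
$\theta\ell^{-3}\le\delta$, the pair $(H^+,F^+)$ is a profile if $\delta$ is
small. It is $C\theta^2$-close on $\Omega_{\tau-2\delta}$.

We also need an integral bound. We have $\phi_s=S(R/g+\omega)$ and
$\nabla'\phi=S\nabla'w+\nabla'\Gamma$. Hence \eqref{derw}, \eqref{GammaL1}, and
\eqref{star} give
\begin{equation}\label{gradphi}
\|(\nabla'\phi,\phi_s)\|_{L_2}\le C\epsilon .
\end{equation}

{\em Step 3: The new residual.}
Put $p=\nabla'\phi+\phi_s\bn/H_s$. Then $\bn^+=(H_s^+/H_s)\bn-p$, and for a.e.\
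$s$
$$
R^+=R-g\phi_s-b\cdot\nabla'\phi-(F^+-F)+Ap\cdot p/H_s^+ .
$$
Write $[S,g]f=S(gf)-gSf$. Substituting $j=-g\omega-b\cdot\nabla'w$, we get
$$
R^+=g(I-S)(R/g)+[S,g]\omega+[S,b]\cdot\nabla'w
-b\cdot\nabla'\Gamma-\cK\Gamma+Ap\cdot p/H_s^+ .
$$
By \eqref{smoothR}, \eqref{incr}, \eqref{Sj}, and \eqref{Gammasup}, every term
is bounded by $C\theta^2$.

Next we estimate the norms $\|\cdot\|_*$. The first term contributes
$C\epsilon^2$. Since $g$ and $b$ are Lipschitz in $z'$, the commutators
contribute $C\ell\epsilon$ by \eqref{derw}. By \eqref{GammaL1}, the two terms
with $\Gamma$ contribute $C\theta^{1/2}\ell^{-2}\epsilon\le C\ell\epsilon$. The
last term contributes $C\theta\epsilon$ by \eqref{gradphi}. In view of
\eqref{star},
\begin{equation}\label{newR}
|R^+|\le C\theta^2,\qquad\cR^+(\tau-2\delta)\le C\ell^2\epsilon^2 .
\end{equation}

{\em Step 4: Estimate of $w-Sw$.}
In this step the measure is $dr\,dz'$. We claim that
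\begin{equation}\label{compact}
\|w-Sw\|_{L_2(\Omega_{\tau-3\delta})}\le C\kappa^{1/2}\epsilon .
\end{equation}
Fix a nonnegative and nonzero $\vartheta_0\in C_0^\infty((1/2,1))$. Given
$(z',r)\in\Omega_{\tau-\delta}$, put
$\vartheta(s')=\vartheta_0((s'-s)/\kappa)$. Let $W_1(z',r)$ and $W_2(z',r)$ be
the averages of $w(z',\cdot)$ with respect to $\vartheta\sigma\,ds'$ and
$\vartheta\,dr'$. Both measures have mass at least $\kappa^{M+1}/C$. By
\eqref{dw}, \eqref{derw}, and Cauchy's inequality,
$$
|w-W_1|+|w-W_2|\le C\Big(\kappa\int_s^\tau(R^2+\cD)\,ds'\Big)^{1/2}
+C\nu(\{r'>r\}).
$$
Fubini's theorem and \eqref{struct} then give
$$
\|w-W_1\|_*+\|w-W_2\|_*\le C(\kappa^{1/2}+\theta^{1/2})\epsilon
\le C\kappa^{1/2}\epsilon .
$$
By \eqref{var} and \eqref{derw},
$$
\|W_2\|_*+\|\nabla'W_1\|_*\le C\kappa^{-M-1}\epsilon .
$$
Multiplying \eqref{flux} by $\sigma\vartheta'$ and integrating in the level, we
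find
$$
\partial_t\int\vartheta w\,dr'=\Div'\int\vartheta\sigma A\nabla'w\,ds'
+\int\vartheta'\sigma j\,ds'.
$$
Thus $\partial_tW_2=\Div'G+G_0$ with
$\|(G,G_0)\|_*\le C\kappa^{-M-2}\epsilon$.

Let $T$ be a standard mollification in $x'$ at the scale
$\ell^{1/2}=\kappa^{M+3}$, and write
$$
w=(w-W_1)+(I-T)W_1+T(W_1-W_2)+TW_2 .
$$
The first three terms have norm $\|\cdot\|_*$ at most $C\kappa^{1/2}\epsilon$.
For the last one,
$$
\|(I-S)TW_2\|_*\le C\ell\,\|\nabla_{z'}TW_2\|_*
\le C\ell^{1/2}\kappa^{-M-2}\epsilon=C\kappa\epsilon .
$$
Since $|w-Sw|\le C\theta$, the claim follows from \eqref{star}.

{\em Step 5: The new energies.}
We first bound $q_0$ on $\Omega_{\tau-3\delta}$. Fix $(z',r)$, and let
$Z=\{x_n:\rho>r\}$. The symmetric difference of $Z$ and $(h,3)$ has measure
$2|Z\cap(-3,h)|$ and lies within distance $2\lambda$ of $h$.

If this measure is positive, then there is a point $y\in(h,H+\lambda]$ at which
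$u\le s$. By $\lambda$-closeness, $u\le s+4\lambda$ on $(-3,y)$. The function
$H(z',\max(u,s))$ is absolutely continuous in $x_n$ on this interval. This
remains true for $s=0$ in case (I), because then $\sigma\ge r>0$ at all levels
with $\gamma>0$. The function takes the same value at both ends, and its
derivative is $H_su_n1_Z$. Hence
$$
|Z\cap(-3,y)|=\int_{Z\cap(-3,y)}V_n\,dx_n ,
$$
and by Cauchy's inequality $|Z\cap(-3,y)|\le\nu(\{r'>r\})$.

Therefore $q_0\le4\lambda\nu(\{r'>r\})$, and
$\iint q_0\,dr\,dz'\le C\lambda\epsilon^2$ by \eqref{struct}. By \eqref{var},
$$
q^+=q_0+\tfrac12(w-Sw-\Gamma)^2 .
$$
The bounds \eqref{GammaL1} and \eqref{Gammasup} give
$\iint\Gamma^2\,dr\,dz'\le C\theta\epsilon^2$. Together with \eqref{compact},
$$
\cX^+(\tau-3\delta)\le C\kappa\epsilon^2=C\delta^4\epsilon^2 .
$$
Next, $V^+=V-\nabla'\phi-\phi_s\nabla u$ and $|\nabla u|\le C(1+|V|)$. Hence
$\cV^+(\tau-3\delta)\le C\epsilon^2$ by \eqref{one} and \eqref{gradphi}. We now
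apply Lemma \ref{cacc} to the new profile and use \eqref{newR}:
$$
\cV^+(\tau-4\delta)\le C(\delta^2+\ell^2+\theta\delta^{-1})\epsilon^2 .
$$
For small $\delta$, the sum of the three new energies is at most
$\delta\epsilon^2$. Finally, the value of $\theta$ which corresponds to
$\delta^{1/2}\epsilon$ is at least $\theta^{3/2}$, and this exceeds $C\theta^2$.
The proposition is proved.
\end{proof}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}
We apply Proposition \ref{step} with parameters
$$
\epsilon_k=\delta_k^{L_k},\qquad\delta_{k+1}=\delta_k^{1+1/(4L_k)},\qquad
L_{k+1}\in\{L_k,L_k+1/8\},
$$
on the sets $\Omega_{\tau_k}$, where $\tau_0=3/4$ and
$\tau_{k+1}=\tau_k-4\delta_k$. With either choice of $L_{k+1}$ we have
$\epsilon_{k+1}\ge\delta_k^{1/2}\epsilon_k$. We shall arrange that
$\delta_{k+1}\le\delta_k/2$. For small $\delta_0$ it follows that
$\tau_k\ge5/8$, and by \eqref{incr} all the profiles satisfy \eqref{small} with
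the bound $1/(8K)$.

We have to verify \eqref{smoothR}. For $k=0$ we use the traveling wave, whose
residual is zero. Let $k\ge1$. Summing \eqref{incr} over the previous steps
gives
$$
|\partial^\alpha(\nabla'H_k,\partial_sH_k,F_k)|
\le C_\alpha\ell_{k-1}^{-|\alpha|}.
$$
By the chain rule, $R_k/g_k$ satisfies bounds of the same form. The constants
do not depend on $k$ or on the choice of the exponents $L_i$. Also
$$
\ell_k/\ell_{k-1}\le\delta_k/\delta_{k-1}\le\delta_k^{1/(5L_k)}.
$$
Taking $N=\lceil15L_k^2\rceil$ in \eqref{taylor}, we get
$|(I-S)(R_k/g_k)|\le C_N\delta_k^{3L_k}$. Thus \eqref{smoothR} holds whenever
$\delta_k\le\bar\delta(L_k)$, for a positive function $\bar\delta$ depending
only on $n,K,M$. We may assume that
$\bar\delta(L)\le\min(\delta_*,2^{-4L})$.

Fix a small $\delta_0\le\bar\delta(L_0)$. Set $L_{k+1}=L_k+1/8$ if
$\delta_{k+1}\le\bar\delta(L_k+1/8)$, and $L_{k+1}=L_k$ otherwise. Then
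$\delta_k\le\bar\delta(L_k)$ and $\delta_{k+1}\le\delta_k/2$ for all $k$, and
$L_k\to\infty$.

To start the iteration, note that $(H_0,F_0)$ is $\eta$-close on $\Omega_1$ by
hypothesis. Hence $\cX(1)\le C\eta^2$. Lemma \ref{chain} gives
$\cV(7/8)\le C$, and then Lemma \ref{cacc} gives $\cV(3/4)\le C\eta$. So
$(H_0,F_0)$ is $\epsilon_0$-accurate on $\Omega_{3/4}$ if $\eta$ is small.

Since $L_k\to\infty$, we have
$\sum_k\theta_k\ell_k^{-|\alpha|}\le C_\alpha$ for every $\alpha$. By
\eqref{incr}, the functions $H_k$, $\partial_sH_k$, and $F_k$ converge uniformly
on $\Omega_{5/8}$, together with all their derivatives in $z'$. The limit $H$
satisfies \eqref{est}. It is $\theta$-close for every $\theta>0$, so that
$H=h$ and
$$
\{\rho>r\}=\{x_n>h(z',\gamma(r))\}\qquad\text{for }r\in I_{5/8}.
$$
This gives the description of $\{u>s\}$. Letting $r\to0$ in case (I) gives that
of $\{\rho>0\}$. The theorems are proved.\qed

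\medskip
Since $R_k\to0$, the limit also satisfies
\begin{equation}\label{limit}
A\bn\cdot\bn/h_s=F_*+\cK h\qquad\text{for a.e.\ }s,\qquad\bn=e_n-\nabla'h .
\end{equation}
In case (I) the right-hand side tends to $-h_t(z',0)$ as $s\to0$, which is
Darcy's law. In case (II) it jumps by $-h_t\,|\gamma^{-1}(s)|$ at the level
$s$, which is the Stefan condition. This justifies Remark \ref{darcy}.

\section{Compactly supported solutions}\label{sec6}

In this section we prove Theorem \ref{thm3}. The constants may now depend also
on $m$ and on the initial data. Let $\beta=n(m-1)+2$. We use the following
known facts.
\begin{itemize}
\item[(a)] Solutions of \eqref{filt} satisfy the comparison principle and
conserve mass \cite{V07}. Since $\Phi'(r)\ge r^{m-1}/K$, we have
$\rho\le Ct^{-n/\beta}$ \cite{V06}.
\item[(b)] Bounded nonnegative solutions of
$\rho_t=\Div(c(t,x)\rho^{m-1}\nabla\rho)$ with $1/K\le c\le K$ satisfy interior
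H\"older estimates. These depend only on $n,m,K$, and the bound for $\rho$
\cite{DGV}.
\item[(c)] The Barenblatt solution is the only nonnegative solution of
$\rho_t=\Delta\rho^m$ with finite mass whose initial trace is a given point
mass \cite{Pi}. For a mass at the origin its pressure is
$(R_B(t)^2-|x|^2)_+/(2\beta t)$, where $R_B(t)=R_B(1)t^{1/\beta}$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $\rho_\Lambda(t,x)=\Lambda^n\rho(\Lambda^\beta t,\Lambda x)$. It solves
\eqref{filt} with $\Phi_\Lambda(r)=\Lambda^{nm}\Phi(\Lambda^{-n}r)$, whose
derivative has the same bounds as $\Phi'$. As $\Lambda\to\infty$,
$$
\Phi_\Lambda(r)\to r^m,\qquad
\gamma_\Lambda(r)=\frac{\Phi_\Lambda(r)}r+\int_0^r\frac{\Phi_\Lambda(y)}{y^2}\,dy
\to\frac m{m-1}r^{m-1}
$$
locally uniformly.

By (a), the pressure $u_\Lambda$ is bounded at $t=1$, uniformly in $\Lambda$. We
compare with the traveling waves $u=c(ct-x\cdot e+d)_+$, $|e|=1$. This shows
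that the radius of the support of $\rho_\Lambda$ increases by at most $C$ for
$1\le t\le2$. The same argument applies to $\rho$ for $0\le t\le1$. Summing
over dyadic time intervals, we get
\begin{equation}\label{supp}
\operatorname{supp}\rho_\Lambda(t)\subset\{|x|\le Ct^{1/\beta}\}
\qquad\text{for }t\ge\Lambda^{-\beta}.
\end{equation}
By (a) and (b), the functions $\rho_\Lambda$ are precompact for locally uniform
convergence in $\{t>0\}$. Every limit solves the porous medium equation and has
the same mass as $\rho$. By \eqref{supp}, its initial trace is concentrated at
the origin. By (c), $\rho_\Lambda$ converges to the Barenblatt solution.

The supports converge as well. Let $t_1\in[1/2,2]$ and $|x_0|>R_B(t_1)$. Choose
a small ball $B$ centered at $x_0$ and a time $t_2\in(t_1,3)$ such that the
Barenblatt solution vanishes in $(0,t_2)\times B$. By \eqref{supp}, there is a
small $t_0>0$ such that $\rho_\Lambda=0$ in $B$ for $t$ near $t_0$ and all large
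$\Lambda$. Moreover, $\int_{t_0}^{t_2}\!\int_B\rho_\Lambda\to0$. Lemma \ref{DG}
ii) shows that, for large $\Lambda$, $\rho_\Lambda$ vanishes in a fixed
neighborhood of $(t_1,x_0)$. By compactness, for each $\epsilon>0$ and all
large $\Lambda$,
\begin{equation}\label{suppconv}
\{|x|\le R_B(t)-\epsilon\}\subset\{\rho_\Lambda(t)>0\}
\subset\{|x|\le R_B(t)+\epsilon\},\qquad\tfrac12\le t\le2 .
\end{equation}

Now let $|x_0|=R_B(1)$ and $c=R_B'(1)$. Rotate the coordinates so that
$e_n=-x_0/|x_0|$. For small $d>0$, put
$$
\tilde\rho(t,x)=d^{-1/(m-1)}\rho_\Lambda(1+dt/c,\,x_0+dx),\qquad
\tilde u(t,x)=\frac{u_\Lambda(1+dt/c,\,x_0+dx)}{cd}.
$$
Then $\tilde\rho_t=\Div(\tilde\rho\nabla\tilde u)$ and
$\tilde u=\tilde\gamma(\tilde\rho)$. Both $\tilde\gamma(r)$ and
$r\tilde\gamma'(r)$ are comparable to $r^{m-1}$, with constants independent of
$d$ and $\Lambda$. Thus (I) holds with fixed constants on the range where
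$\tilde u\le5$. Let $\eta$ be the corresponding number in Theorem \ref{thm1}.

The Barenblatt pressure, rescaled in the same way, equals $(x_n+t+O(d))_+$ in
$Q$. We first fix $d$ small and then take $\Lambda$ large. By the uniform
convergence and \eqref{suppconv}, $\tilde\rho$ satisfies the hypotheses of
Theorem \ref{thm1}, uniformly in $x_0$. By \eqref{suppconv} again, the boxes in
which the theorem gives smoothness cover the free boundary of $\rho_\Lambda$ at
$t=1$. Hence the free boundary of $\rho$ is smooth near $t=\Lambda^\beta$ for
all large $\Lambda$. Its velocity is given by \eqref{limit}.
\end{proof}

\section{Appendix}

We prove Lemma \ref{chain}. Let $f$ be nondecreasing and Lipschitz. In case (I)
assume first that $f$ is constant near $0$. Then
$\nabla f(u)\in L_{2,\mathrm{loc}}$, and $\beta(r)=\int_0^rf\circ\gamma$ is
convex. For $y$ of either sign,
$$
\big(\rho(t+y)-\rho(t)\big)f(u(t))\le\beta(\rho(t+y))-\beta(\rho(t)).
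$$
Multiply by a test function $\zeta\ge0$, integrate, and divide by $|y|$. The
difference quotients of $\rho$ converge to $\rho_t$ locally in $L_2(H^{-1})$.
Letting $y\to0$ from both sides, we obtain the asserted identity for
$\psi=\zeta f$. By linearity it holds for all test functions $\zeta$ and
without the monotonicity of $f$.

Taking $f(s)=s$ in case (II) and $f(s)=\max(s,\kappa)$ in case (I) shows that
$\sigma|\nabla u|^2$ is locally integrable. We can then let $\kappa\to0$ in the
identity for $f(\max(s,\kappa))$, which removes the restriction on $f$. The
choice $\psi=\zeta^2s$ and Cauchy's inequality give the stated local bound.

Finally, expand a general $\psi$ in a Fourier series in $z$ on a large cube, and
multiply it by a cutoff which equals $1$ on its support. The Lipschitz norms of
the coefficients decay faster than any power, so the identities for the
individual terms can be summed. The lemma is proved.

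\begin{thebibliography}{99}

\bibitem{AL} H. W. Alt and S. Luckhaus, Quasilinear elliptic-parabolic
differential equations, Math. Z. 183 (1983), 311--341.

\bibitem{ACS} I. Athanasopoulos, L. Caffarelli, and S. Salsa, Phase transition
problems of parabolic type: flat free boundaries are smooth, Comm. Pure Appl.
Math. 51 (1998), 77--112.

\bibitem{Br} Y. Brenier, $L^2$ formulation of multidimensional scalar
conservation laws, Arch. Ration. Mech. Anal. 193 (2009), 1--19.

\bibitem{CVW} L. A. Caffarelli, J. L. V\'azquez, and N. I. Wolanski, Lipschitz
continuity of solutions and interfaces of the $N$-dimensional porous medium
equation, Indiana Univ. Math. J. 36 (1987), 373--401.

\bibitem{CW} L. A. Caffarelli and N. I. Wolanski, $C^{1,\alpha}$ regularity of
the free boundary for the $N$-dimensional porous media equation, Comm. Pure
Appl. Math. 43 (1990), 885--902.

\bibitem{Ca} J. Carrillo, Entropy solutions for nonlinear degenerate problems,
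Arch. Ration. Mech. Anal. 147 (1999), 269--361.

\bibitem{CP} G.-Q. Chen and B. Perthame, Well-posedness for non-isotropic
degenerate parabolic-hyperbolic equations, Ann. Inst. H. Poincar\'e Anal. Non
Lin\'eaire 20 (2003), 645--668.

\bibitem{CKV} M. Chipot, D. Kinderlehrer, and G. Vergara-Caffarelli, Smoothness
of linear laminates, Arch. Rational Mech. Anal. 96 (1986), 81--96.

\bibitem{Da} C. M. Dafermos, The second law of thermodynamics and stability,
Arch. Rational Mech. Anal. 70 (1979), 167--179.

\bibitem{DH} P. Daskalopoulos and R. Hamilton, Regularity of the free boundary
for the porous medium equation, J. Amer. Math. Soc. 11 (1998), 899--965.

\bibitem{DR} P. Daskalopoulos and E. Rhee, Free-boundary regularity for
generalized porous medium equations, Commun. Pure Appl. Anal. 2 (2003),
481--494.

\bibitem{DFS} D. De Silva, N. Forcillo, and O. Savin, Perturbative estimates
for the one-phase Stefan problem, Calc. Var. Partial Differential Equations 60
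(2021), Paper No. 219.

\bibitem{DGV} E. DiBenedetto, U. Gianazza, and V. Vespri, \emph{Harnack's
inequality for degenerate and singular parabolic equations}, Springer, 2012.

\bibitem{Do} H. Dong, Gradient estimates for parabolic and elliptic systems
from linear laminates, Arch. Ration. Mech. Anal. 205 (2012), 119--149.

\bibitem{FGJ} F. Ferrari, D. Giovagnoli, and D. Jesus, A transmission problem
arising from the two-phase Stefan problem, arXiv:2608.24734.

\bibitem{KKV} C. Kienzler, H. Koch, and J. L. V\'azquez, Flatness implies
smoothness for solutions of the porous medium equation, Calc. Var. Partial
Differential Equations 57 (2018), Paper No. 18.

\bibitem{Ko98} H. Koch, Classical solutions to phase transition problems are
smooth, Comm. Partial Differential Equations 23 (1998), 389--437.

\bibitem{Ko99} H. Koch, \emph{Non-Euclidean singular integrals and the porous
medium equation}, Habilitation thesis, Heidelberg, 1999.

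\bibitem{KN} H. Koch and N. Nadirashvili, Partial analyticity and nodal sets
for nonlinear elliptic systems, preprint, 2015.

\bibitem{KS} D. Kriventsov and M. Soria-Carro, A parabolic free transmission
problem: flat free boundaries are smooth, arXiv:2402.16805.

\bibitem{LWZ} J. Liu, J. Wang, and M. Zhou, Free boundary regularity for the
porous medium equation, arXiv:2610.25740.

\bibitem{Mo} J. Moser, A new technique for the construction of solutions of
nonlinear differential equations, Proc. Nat. Acad. Sci. U.S.A. 47 (1961),
1824--1831.

\bibitem{Na} N. Nadirashvili, On stationary solutions of two-dimensional Euler
equation, Arch. Ration. Mech. Anal. 209 (2013), 729--745.

\bibitem{Pi} M. Pierre, Uniqueness of the solutions of $u_t-\Delta\varphi(u)=0$
with initial datum a measure, Nonlinear Anal. 6 (1982), 175--187.

\bibitem{V06} J. L. V\'azquez, \emph{Smoothing and decay estimates for
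nonlinear diffusion equations}, Oxford University Press, 2006.

\bibitem{V07} J. L. V\'azquez, \emph{The porous medium equation. Mathematical
theory}, Oxford University Press, 2007.

\end{thebibliography}
\end{document}
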